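\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sU}{\mathsf{U}}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

\begin{document}

\title{Artin groups avoiding six triangles are CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Artin group acts properly and cocompactly on a $\CAT(0)$ space whenever its defining graph has no triangle with labels $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(2,3,6)$, $(2,4,4)$ or $(3,3,3)$. This covers all two-dimensional Artin groups of hyperbolic type, all Artin groups of extra-large type, and all Artin groups, of any dimension, with no label $3$ or $4$. The main step is to construct compact nonpositively curved classifying spaces for dihedral Artin groups in which the two generators meet at nearly the angle of the Moussong metric.
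\end{abstract}

\maketitle

\section{Introduction}

Consider a finite simplicial graph with vertex set $S$, in which each edge $st$ carries an integer label $m_{st}\geq 2$. Its \emph{Artin group} $A_S$ is generated by $S$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having $m_{st}$ letters. The graph is the \emph{defining graph} of $A_S$. Making the generators involutions yields a Coxeter group, and Moussong \cite{Mou} proved that Coxeter groups are $\CAT(0)$: they act properly and cocompactly by isometries on proper $\CAT(0)$ spaces.

\smallskip

Which Artin groups are $\CAT(0)$ is one of the basic questions about them \cite[Problem~4]{ChP}. The expected answer was that all of them are \cite[Conj~1.1]{Hae}, but a counterexample on $116$ generators was found recently \cite{OAI}. Positive results are known for right-angled Artin groups \cite{CD2}, for several families of dimension two \cite{BM,BC} and three \cite{Bra,Bell}, and for braid groups on at most seven strands \cite{BM2,HKS,Jeo}. The closest to this article is the theorem of Haettel \cite{Hae} that $A_S$ is $\CAT(0)$ if all its labels are at least $5$.

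\smallskip

Much larger classes admit $\CAT(0)$ actions that are not proper. The modified Deligne complex is $\CAT(0)$ for two-dimensional Artin groups \cite{CD}, and more generally for locally reducible ones \cite{Ch}. For two-dimensional Artin groups of hyperbolic type, Martin and Przytycki \cite{MP} showed that there is enough room in its angles to cone off the fixed trees of the generators and keep the complex $\CAT(-1)$. We use the same spare angle for a different purpose, namely to get rid of the stabilisers.

\medskip

\paragraph{Statement of results.} Our main result is the following.

\begin{theoremalph}\label{thm:main}
Suppose that the defining graph of $A_S$ contains no triangle with labels
\[
(2,3,3),\quad (2,3,4),\quad (2,3,5),\quad (2,3,6),\quad (2,4,4)\quad\text{or}\quad (3,3,3).
\]
Then $A_S$ is the fundamental group of a compact locally $\CAT(0)$ space. In particular, $A_S$ is a $\CAT(0)$ group.
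\end{theoremalph}

Equivalently, the hypothesis says that each triangle either has two labels equal to $2$, or has labels satisfying $\frac1p+\frac1q+\frac1r<1$. It puts no bound on the dimension of $A_S$. It cannot simply be dropped, because of the example of \cite{OAI}, whose triangles include $(3,3,3)$ and $(2,3,3)$. We prove nothing about graphs containing one of the six triangles; in particular Theorem~\ref{thm:main} does not apply to braid groups on four or more strands.

The following special cases are immediate. To our knowledge, each of them is new.

\begin{coralph}\label{cor:classes}
The following Artin groups are $\CAT(0)$:
\begin{itemize}
\item two-dimensional Artin groups of hyperbolic type;
\item Artin groups of extra-large type (all labels $\geq 4$), and more generally those of large type (all labels $\geq3$) with no $(3,3,3)$ triangle;
\item Artin groups with no label equal to $3$ or $4$.
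\end{itemize}
\end{coralph}

\paragraph{Dihedral blocks.} The space in Theorem~\ref{thm:main} is assembled from products of blocks. There is one block for each generator, and one for each \emph{dihedral} Artin group $A_{st}$, the Artin group of a single edge, with $m_{st}\geq3$. Throughout the article we put
\[
\delta=10^{-3},\qquad \alpha_2=\frac\pi2,\qquad \alpha_m=\pi-\frac{\pi}{m}-6\delta\quad (m\geq3).
\]
The corresponding angle in the Moussong metric is $\pi-\frac\pi m$.

\begin{theoremalph}\label{thm:blocks}
Given finitely many integers $m\geq 3$, there is a compact locally $\CAT(0)$ space $N$ with $\pi_1N=\Z$, with a base point $o$ near which $N$ is an interval ending at $o$, and with the following property. For each of the given $m$, there is a compact locally $\CAT(0)$ space $M_m$ containing two copies $N_s,N_t$ of $N$, meeting only in their base points $o$, such that:
\begin{enumerate}[(i)]
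\item $\pi_1(M_m,o)=A_{st}$ with $m_{st}=m$, and the generator of $\pi_1N$ represents $s$ in $N_s$ and $t$ in $N_t$;
\item near $o$, the space $M_m$ is a Euclidean sector of angle $\alpha_m$, with sides $N_s$ and $N_t$;
\item near any other point of $N_s$, the inclusion $N_s\subset M_m$ is isometric to the inclusion $N\times\{0\}\subset N\times[0,1)$, and likewise for $N_t$.
\end{enumerate}
\end{theoremalph}

\paragraph{Strategy of the proof.} Gluing dihedral pieces along the generators is also the approach of \cite{BM} and \cite{Hae}. There the generators are closed geodesics through a common point, and the angles that can be achieved between them restrict the labels. Here a generator is represented by a thicker space $N$, whose base point lies far from its closed geodesics. With the blocks at hand, Theorem~\ref{thm:main} follows from Moussong's Lemma.

To build a block, we combine two actions of $A_{st}$. It acts properly and cocompactly on the product $T\times\R$ of a tree and a line. It also acts on the Euclidean cone $C$ that models the Deligne complex near a vertex, and this action has the angles we want. The action on $T\times C\times\R$ has both virtues, but it is far from cocompact. Taking a convex hull does not help, since the closed convex hull of an orbit contains $T\times\{p\}\times\R$ for some $p\in C$ other than the apex.

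Instead we cut out a cocompact subset that is not convex, but is $\CAT(0)$ in its own length metric. This is done in two steps, first along $T$, using convex subsets of $C$ that come from the Hecke group, and then along $\R$. The guiding principle, due to Alexander, Berg and Bishop \cite{ABB} for manifolds, is that a boundary which is concave in only one direction does not create positive curvature. We do not use their theorem, and rely on Reshetnyak's gluing theorem instead.

\medskip

\paragraph{Organisation of the article.} Section~\ref{sec:prelim} contains two gluing lemmas and the facts we need about dihedral Artin groups. In Section~\ref{sec:comb} we construct $N$. The two cuts are made in Sections~\ref{sec:tree} and~\ref{sec:centre}. In Section~\ref{sec:gluing} we prove Theorems~\ref{thm:blocks} and~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gluing}
All our $\CAT(0)$ spaces are complete. We call an invariant set \emph{cocompact} if it is covered by the translates of a compact subset. By Reshetnyak's theorem \cite[Thm~II.11.1]{BH}, gluing two $\CAT(0)$ spaces along isometric closed convex subsets gives a $\CAT(0)$ space, in which both are convex.

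Let $T$ be a locally finite tree with edges of length $1$, and let $C$ be a $\CAT(0)$ space. Suppose that we are given a closed convex set $K_\nu\subset C$ for each vertex $\nu$ of $T$, such that $K_\tau=K_\nu\cap K_{\nu'}$ is nonempty for each edge $\tau=\nu\nu'$. Let $B(T,K)$ be obtained by gluing the \emph{pieces} $\{\nu\}\times K_\nu$ and $\tau\times K_\tau$ along the sets $\{\nu\}\times K_\tau$. It has an injective $1$-Lipschitz map to $T\times C$, which we use to name its points. Applying Reshetnyak's theorem over finite subtrees gives:

\begin{lem}\label{lem:tree}
$B(T,K)$ is $\CAT(0)$. Its pieces are convex, and each geodesic segment is a finite concatenation of geodesic segments of pieces.
\end{lem}

\begin{lem}\label{lem:two}
Let $Z$ be a closed connected subset of a $\CAT(0)$ space. Suppose that the intersection of $Z$ with some closed ball about each of its points is a union of at most two closed convex sets. Then the length metric of $Z$ is complete, locally $\CAT(0)$, and induces the subspace topology.
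\end{lem}

\begin{proof}
After shrinking the ball, its centre $x$ lies in each of the convex sets that meet it. A path from one set to the other passes through their intersection, so their union with its length metric is their gluing along that intersection. Hence it is $\CAT(0)$. In this union the distance from $x$ equals the ambient distance, so the two topologies agree. Completeness follows, since $Z$ is closed.
\end{proof}

\subsection{Dihedral Artin groups}
Fix $m\geq3$. Let $G=A_{st}$ with $m_{st}=m$, and put
\[
\beta=\pi/m,\qquad \lambda=2\cos\beta .
\]
The group $G$ is torsion-free. Let $\chi\colon G\to\Z$ send $s$ and $t$ to $1$. Let $z$ be the generator of the centre, equal to $(st)^m$ for $m$ odd and to $(st)^{m/2}$ for $m$ even.

\smallskip

\paragraph{The cone.} Let $L$ be the graph whose vertices are the cosets $g\langle s\rangle$ and $g\langle t\rangle$, with an edge $g$ of length $\beta$ joining these two for each $g\in G$. By \cite[Lem~6]{AS}, each cycle in $L$ has at least $2m$ edges. Thus the Euclidean cone $C$ over $L$ is $\CAT(0)$ \cite[Thm~II.3.14]{BH}. It consists of sectors $C_g$ of angle $\beta$, glued along rays. We denote its apex by $0$, write $|p|=d(0,p)$, and identify a vertex $c$ of $L$ with the unit vector on its ray. If $c$ is an end of the edge $g$, the \emph{$c$-coordinates} on $C_g$ are the Cartesian coordinates $(x,y)$ in which $c=(1,0)$ and the other end is $(\cos\beta,\sin\beta)$.

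\smallskip

\paragraph{The tree.} The Hecke group $H<\mathrm{PSL}_2(\R)$ is generated by
\[
\sP=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad \sJ=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Put $\sU=\sP\sJ$. The following facts are classical \cite{Hec}. The group $H$ is discrete, and $H=\langle\sU\rangle*\langle\sJ\rangle\cong\Z/m*\Z/2$. The translates of the ideal $m$-gon with vertices $\sU^i\infty$ tile the hyperbolic plane. The stabiliser of this polygon is $\langle\sU\rangle$, and the stabiliser of $\infty$ is $\langle \sP\rangle$. Let $T$ be the tree dual to the tiling. Let $\nu_0$ be the vertex dual to the polygon above, and let $\tau_1$ be the edge dual to its side $0\infty$. The polygons with a given ideal vertex form a line in $T$. For the vertex $\infty$, the element $\sP$ translates this line by one edge.

The assignment $s\mapsto\sP$, $t\mapsto\sJ\sP\sJ^{-1}$ defines a homomorphism $G\to H$ with kernel $\langle z\rangle$ and with image of index at most $2$. Indeed, for $m$ odd, $G/\langle z\rangle\cong\Z/m*\Z/2$ has free factors generated by $st$ and $(st)^{(m-1)/2}s$, which map to $\sU^2$ and $\sJ$. For $m$ even, $G/\langle z\rangle\cong\Z/\frac m2*\Z$ has free factors generated by $st$ and $s$. These map to $\sU^2$ and $\sU\sJ$, and $\langle\sU^2\rangle*\langle\sU\sJ\rangle$ has index $2$ in $H$.

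We let $g\in G$ act on $\R$ by $h\mapsto h+\delta\chi(g)$. Since $\chi(z)\neq0$, the action of $G$ on $T\times\R$ is proper and cocompact, and hence free.

Let $e_1,e_2$ be the standard basis of $\R^2$. To a vertex $c$ of $L$ we associate a vector, defined up to sign:
\[
v_c=\pm ge_1\ \text{ for } c=g\langle s\rangle,\qquad v_c=\pm ge_2\ \text{ for } c=g\langle t\rangle .
\]
It represents an ideal vertex of the tiling. Let $\ell_c\subset T$ be the line of polygons with that vertex. Each ideal vertex comes from at most two $\langle z\rangle$-orbits of vertices of $L$, one of each type.

For $g\in G$ let $\tau_g=g\tau_1$, and let $\mu_g$ be its midpoint. If the edge $g$ of $L$ has ends $c,c'$, then $\ell_c\cap\ell_{c'}=\tau_g$. We parametrise $\ell_c$ by arclength so that $\ell_c(\chi(g))=\mu_g$ for all $g\in c$. Then $g\ell_c(u)=\ell_{gc}(u+\chi(g))$ for all $g\in G$.

The Euclidean norm $\|(a,b)\|^2=a^2-\lambda ab+b^2$ is invariant under $\sU$. So for a vertex $\nu=\eta\nu_0$ of $T$, with $\eta\in H$, we can put $\|v\|_\nu=\|\eta^{-1}v\|$.

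\begin{lem}\label{lem:hecke}
Let $\nu$ be a vertex of $T$ and let $c$ be a vertex of $L$.
\begin{enumerate}[(a)]
\item If $c',c''$ are distinct neighbours of $c$, then $\|v_{c'}\|_\nu+\|v_{c''}\|_\nu\geq\lambda\|v_c\|_\nu$. Only finitely many neighbours $c'$ have $\|v_{c'}\|_\nu$ below any given bound.
\item If $\nu\in\ell_c$, then $\|v_c\|_\nu=1$. If moreover $g$ is an edge from $c$ to $c'$ and $n=d(\nu,\mu_g)$, then $\|v_{c'}\|_\nu^2=\lambda^2n^2+\sin^2\beta$.
\item We have $\|v_c\|_\nu\geq\big(1+d(\nu,\ell_c)\big)\cos\frac\beta2$. In particular, $\|v_c\|_\nu\geq\sqrt3$ if $\nu\notin\ell_c$, and only finitely many $\langle z\rangle$-orbits of vertices $c$ have $\|v_c\|_\nu$ below any given bound.
\end{enumerate}
\end{lem}

\begin{proof}
There is $\eta\in H$ with $v_c=\pm\eta e_1$ such that the edges $g$ at $c$ are indexed by $j\in\Z$, with $\tau_g=\eta\sP^j\tau_1$ and with other end $c'$ satisfying $v_{c'}=\pm\eta(j\lambda,1)$. This gives (a). For (b) we may assume that $\eta=1$ and $\nu=\nu_0$, which is the common vertex of $\tau_1$ and $\sP\tau_1$. Then $n=|j-\frac12|$, and the formula is a direct computation.

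For (c), assume that $\nu=\nu_0$. The vectors $u_i=\sU^ie_1$ are unit vectors, consecutive ones making angle $\beta$. Thus
\[
u_i\sin\beta=u_1\sin i\beta-u_0\sin(i-1)\beta .
\]
Hence, if $u,u'$ represent the ends of a side of a polygon of the tiling, its other vertices are represented by vectors $au+bu'$ with $|a|,|b|\geq1$. (Here the representatives are taken in the orbit of $\pm e_1$.)

Follow a geodesic in $T$ from $\nu_0$, crossing first the side $u_iu_{i+1}$. All vertices of later polygons have representatives in the positive cone of $u_i,u_{i+1}$. At each step, the new vertices are $au+bu'$ with $a,b\geq1$, where $uu'$ is the side just crossed. From the second step on, $u$ or $u'$ was new at the previous step. By induction, a vertex that is new at step $d$ equals $au_i+bu_{i+1}$ with $a,b\geq0$ and $a+b\geq d+1$. Its norm is at least $(a+b)\cos\frac\beta2$.
\end{proof}

\section{The block of a generator}\label{sec:comb}

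Nothing in this section depends on $m$. Put $w=2000+\frac12$ and $l=w/\delta$, so that $2/w<\delta$. For $n\geq0$ let
\[
\kappa(n)=0\ \text{ if } n\leq w,\qquad \kappa(n)=n/2\ \text{ if } n>w .
\]
Glue half-planes $H_j=\{(x,y):y\geq0\}$, for $j\in\Z$, along their boundary lines to form a \emph{book}. View $\R$, with coordinate $u$, as a tree with vertex set $\Z+\frac12$. For a vertex $\nu$, let $K^\circ_\nu$ be the subset of the book given in each page $H_j$ by
\[
x^2+y^2\leq l^2,\qquad x+\kappa(|\nu-j|)\,y\leq0 .
\]
It is convex, since $\kappa\geq0$. Let $\Pi=B(\R,K^\circ)$. We call the line $\{x=y=0\}\subset\Pi$ its \emph{axis}. The \emph{shift} $(u,j)\mapsto(u+1,j+1)$ acts freely on $\Pi$. This action is cocompact, since the width of $K^\circ_\nu\cap H_j$ tends to $0$ as $|\nu-j|\to\infty$. We extend the shift to $\Pi\times\R$ by $h\mapsto h+\delta$.

Let $p_j\in\Pi$ be the point of the $j$-th page with $(u,x,y)=(j,0,l)$. Let $q_j=(p_j,\delta j)\in\Pi\times\R$. Near $q_j$, the space $\Pi\times\R$ is a convex subset of $\R^4$, with coordinates $(u,x,y,h)$. The next lemma provides a convex set in which each $q_j$ is the tip of a sharp spike.

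\begin{lem}\label{lem:spike}
There is a closed convex subset $Q\subset\Pi\times\R$, invariant and cocompact under the shift, which contains all the points $q_j$ and has the following property. Each geodesic in $Q$ starting at $q_j$ makes an angle at most $3\delta$ with the direction $-\partial_y$.
\end{lem}

\begin{proof}
The tube $V=\{x^2+y^2\leq w^2\}\subset\Pi$ is the closed $w$-neighbourhood of the axis, so it is convex. The part $\Pi_j$ of $\Pi$ in the $j$-th page with $|u-j|\leq w$ is the product of an interval and a quarter disc, and is thus a convex subset of $\R^3$. Let $V_j\subset\Pi_j$ be the convex hull of $p_j$ and $V\cap\Pi_j$. Put $Q_0=V\cup\bigcup_jV_j$. This set is closed, connected and invariant.

We claim that $Q_0$ is locally convex, and hence convex \cite[Prop~II.4.14]{BH}. Away from the axis, let $\varphi$ be the angle between $(x,y)$ and the negative $x$-axis. The tangent from $(0,l)$ to the circle of radius $w$ touches it at $\varphi_0=\arcsin\delta>2/w$. So $Q_0$ agrees with $V$ on the open set $\{\varphi<\varphi_0\}$, and also near the axis. On the other hand, a point of $\Pi$ in the $j$-th page with $|u-j|>w$ has $\varphi<2/w$. So on the open subset $\{\varphi>2/w\}$ of that page, $\Pi$ agrees with $\Pi_j$ and $Q_0$ agrees with $V_j$. These open sets cover $\Pi$, which proves the claim.

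Let $f^\pm$ be the Busemann functions of the two ends of the axis in $\Pi$, normalised by $f^\pm=\mp u$ on the axis. They are convex and $1$-Lipschitz, and the shift changes them by $\mp1$. Define
\[
Q=\big\{(p,h)\in Q_0\times\R:\ \pm h+\delta f^\pm(p)\leq\delta f^\pm(p_0)\text{ for both signs}\big\}.
\]
This set is closed, convex and invariant, and contains all $q_j$. Each $(p,h)\in Q$ satisfies $|h|\leq\delta\, d(p,p_0)$. Hence $Q$ is cocompact, and a geodesic in $Q$ starting at $q_0$ makes an angle at most $\delta$ with its projection to $Q_0$. That projection starts in $V_0$. So its angle with $-\partial_y$ has tangent at most $\sqrt2\,w/(l-w)<2\delta$.
\end{proof}

\begin{defin}\label{def:N}
For $\Lambda>0$, let $W_\Lambda$ be obtained from $Q$ by attaching at each $q_j$ one end of a segment of length $\Lambda$. Let $N$ be the quotient of $W_\Lambda$ by the shift, and let $o\in N$ be the image of the free ends of the segments. The length $\Lambda$ will be chosen in Section~\ref{sec:gluing}.
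\end{defin}

The space $W_\Lambda$ is $\CAT(0)$. So $N$ is compact and locally $\CAT(0)$, and $\pi_1N$ is generated by the shift.

\section{Cutting along the tree}\label{sec:tree}

We return to the notation of Section~\ref{sec:prelim}. Fix a vertex $\nu$ of $T$. A vertex $c$ of $L$ is \emph{axial} if $\nu\in\ell_c$. Put
\[
k_c=\tfrac12\big(1+\|v_c\|_\nu\big),\qquad \zeta=1-\cos\beta .
\]
By Lemma~\ref{lem:hecke}, we have $k_c=1$ for axial $c$, and $k_c\geq\frac12(1+\sqrt3)$ otherwise. Moreover, for distinct neighbours $c',c''$ of any $c$ we have
\begin{equation}\label{eq:slack}
k_{c'}+k_{c''}\geq\lambda k_c+\zeta .
\end{equation}
Let $k'_c=1-\zeta/2$ for axial $c$, and $k'_c=k_c$ otherwise. Let $\psi'\colon C\to\R$ be linear on each sector, with $\psi'(c)=k'_c$.

On a sector $C_g$, define $\psi_\nu$ to be the maximum of $\psi'$ and of the functions
\begin{equation}\label{eq:tip}
x+\kappa\big(d(\nu,\mu_g)\big)\,y,
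\end{equation}
one for each axial end $c$ of $g$, written in the $c$-coordinates.

\begin{lem}\label{lem:gauge}
These formulas define a convex function $\psi_\nu$ on $C$, with $\psi_\nu(c)=k_c$.
\end{lem}

\begin{proof}
Let $c$ be an axial end of $g$, let $c'$ be the other end, and let $n=d(\nu,\mu_g)$. The function \eqref{eq:tip} equals $1=k_c$ at $c$. At $c'$ it equals $\cos\beta+\kappa(n)\sin\beta$, and we claim that this is at most $k_{c'}$. This is clear for $n\leq w$. For $n>w$, Lemma~\ref{lem:hecke}(b) and $\cos\beta\geq\frac12$ give
\[
k_{c'}\geq\tfrac12+n\cos\beta\geq\cos\beta+\tfrac n2 .
\]
So each formula takes the value $k_c$ at each end $c$ of its sector, and $\psi_\nu$ is well defined.

The function $\psi_\nu$ is nonnegative, homogeneous, and convex on each sector. Thus it is convex along geodesics through $0$. It remains to consider a geodesic crossing the ray of a vertex $c$, from a sector with other end $c'$ to a sector with other end $c''$. Unfold the two sectors into the plane, so that $c'+c''=\lambda c$. It suffices to find a convex function on their union that is at most $\psi_\nu$ and agrees with it on the ray. If $c$ is axial, take $x$. Otherwise take $\psi'$, which is convex there since $k'_{c'}+k'_{c''}\geq\lambda k'_c$ by \eqref{eq:slack}.
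\end{proof}

For a number $R>0$, let
\[
K_\nu=\{\psi_\nu\leq R\}\subset C,\qquad B=B(T,K).
\]
Each $K_\nu$ lies in the ball of radius $2R$ about $0$, and contains a neighbourhood of $0$ in each individual sector. We have $K_{g\nu}=gK_\nu$, so $G$ acts on the $\CAT(0)$ space $B$.

\begin{lem}\label{lem:finite}
The action of $G$ on $B$ is cocompact. Moreover, a compact subset $\Omega$ of the interior of a sector meets only finitely many of the sets $K_\nu$.
\end{lem}

\begin{proof}
There are finitely many orbits of pieces, so for the first claim it suffices to show that $K_\nu$ is $\langle z\rangle$-cocompact. Choose representatives of the $\langle z\rangle$-orbits of vertices of $L$. Let $\mathcal E$ be the set of edges $cc'$ such that $c$ is a representative and $k_c\leq k_{c'}$. The $\langle z\rangle$-translates of $\mathcal E$ cover $L$.

The set $K_\nu\cap C_{cc'}$ lies in the triangle with vertices $0$, $Rc/k'_c$ and $Rc'/k'_{c'}$. By Lemma~\ref{lem:hecke}(a,c), for any $D$, all but finitely many edges in $\mathcal E$ have $k'_{c'}>D$, and then this triangle is within distance $R/D$ of its side on the ray of $c$. Also, all but finitely many representatives have $k'_c>D$, and then that side has length less than $R/D$. So the union of the triangles over $\mathcal E$ is totally bounded, as required.

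Suppose now that $\Omega\subset C_{cc'}$ meets $K_\nu$. Then $k'_c$ and $k'_{c'}$ are bounded in terms of $\Omega$ and $R$. By Lemma~\ref{lem:hecke}(c), the vertex $\nu$ is at bounded distance from both $\ell_c$ and $\ell_{c'}$. These lines share a single edge, so there are finitely many such $\nu$.
\end{proof}

The functions \eqref{eq:tip} were included so that near the point $Rc$ the space $B$ does not depend on $m$. Let
\[
B_c=\{(u,p)\in B: d(p,Rc)\leq l\}.
\]

\begin{lem}\label{lem:standard}
For $R$ sufficiently large, each $B_c$ is convex in $B$ and is isometric to $\Pi$. The isometry sends $\ell_c(u)$ to $u$, sends the sector $C_g$ with $g\in c$ to the page $H_{\chi(g)}$, and sends the $c$-coordinates $(x,y)$ to $(x-R,y)$. Under these isometries, each $g\colon B_c\to B_{gc}$ is the $\chi(g)$-th power of the shift.
\end{lem}

\begin{proof}
For large $R$, the $l$-ball about $Rc$ in $C$ is isometric to the $l$-ball about the origin in the book. Let $p=(x,y)$ be a point of this ball, in a sector $C_g$ with ends $c,c'$.

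If $\nu\notin\ell_c$, then
\[
\psi_\nu(p)\geq\psi'(p)\geq k_c(x-y\cot\beta)\geq\tfrac12(1+\sqrt3)(R-l-l\cot\beta),
\]
which exceeds $R$ for large $R$. So $K_\nu$ misses the ball.

Suppose that $\nu\in\ell_c$, and let $n=d(\nu,\mu_g)$. We claim that $p\in K_\nu$ if and only if $x+\kappa(n)y\leq R$. Assume this inequality. Then $x\leq R$ and $y\leq l$, and if $n>w$ then $ny\leq2l$. In either case $(1+n)y\leq(1+w)l$. By Lemma~\ref{lem:hecke}(b) we have $k'_{c'}\leq1+n$, so
\[
\psi'(p)\leq\Big(1-\frac\zeta2\Big)R+\frac{(1+w)l}{\sin\beta}.
\]
This is at most $R$ for large $R$, independently of $\nu$ and $g$. If $c'$ is also axial, then $n=\frac12$, and the function \eqref{eq:tip} for $c'$ is at most $R\cos\beta+l\leq R$ at $p$. This proves the claim.

Thus $B_c$ is glued from the same pieces as $\Pi$. It is the closed $l$-neighbourhood in $B$ of the geodesic $\ell_c\times\{Rc\}$, so it is convex, and its metric is the glued one. The last assertion follows from our parametrisation of the lines $\ell_c$.
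\end{proof}

\section{Cutting along the centre}\label{sec:centre}

The element $z$ fixes $E=T\times\{0\}\subset B$, so the action of $G$ on $B$ is not proper. The action on $B\times\R$ is proper, but not cocompact. The goal of this section is the following. For $b=(u,p)\in B$ put $r(b)=|p|$, and use the same notation on $B\times\R$.

\begin{prop}\label{prop:Y}
Let $Z\subset B\times\R$ be a $G$-invariant cocompact subset on which $r\geq R/2$. Then there is a closed $G$-invariant subset $Y\subset B\times\R$ containing $Z$, whose length metric is $\CAT(0)$, and on which $G$ acts freely, properly and cocompactly.
\end{prop}

The \emph{radial segment} of $(u,p)$ consists of the points $(u,ap)$ with $0\leq a\leq1$. It lies in $B$, and the maps $(u,p)\mapsto(u,ap)$ are $1$-Lipschitz. Hence $r$ is the distance from the convex set $E$, so it is convex. We first construct equivariant convex functions away from $E$.

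\begin{lem}\label{lem:F}
For each $\rho>0$ there are continuous functions $F^+,F^-$ on $\{r\geq\rho\}\subset B$ such that:
\begin{enumerate}[(a)]
\item $F^\pm(gb)=F^\pm(b)\mp\chi(g)$ for all $g\in G$;
\item $F^\pm$ are locally convex on $\{r>\rho\}$;
\item $F^\pm$ are nondecreasing functions of $r$ along radial segments.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta\in[0,\beta]$ be the polar angle in a sector. Choose a smooth function $\omega(\theta)=\omega(\beta-\theta)$ with values in $[-1,1]$, equal to $-1$ on $[0,\frac\beta4]$ and to $1$ on $[\frac{3\beta}8,\frac{5\beta}8]$. Consider the following subset of a sector, and a function on it:
\[
\Omega=\big\{\rho\leq r\leq2R,\ \tfrac\beta8\leq\theta\leq\tfrac{7\beta}8\big\},\qquad \phi=r\,(1+\eps\omega(\theta)).
\]
Let $\widehat\Omega$ be the preimage of $\Omega$ in $B$. It is compact by Lemma~\ref{lem:finite}. All sectors are in one $G$-orbit, so the constants below do not depend on the sector.

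\smallskip

\noindent\textbf{Step 1.} For small $\eps>0$, the function $\phi$ is convex along each geodesic of $B$ contained in $\widehat\Omega$.

\smallskip

For small $\eps$ we have $1+\eps\omega+\eps\omega''\geq0$, so $\phi$ is convex on the sector. Only finitely many $K_\nu$ meet $\Omega$, and each of them is convex and contains a neighbourhood of $0$ in the sector. So there is $\eps_0>0$ such that at each $q\in\Omega\cap K_\nu$, every direction within angle $\eps_0$ of $-q$ points into $K_\nu$. For small $\eps$, the vector $-\nabla\phi(q)$ is such a direction.

Consider a unit speed geodesic in $\widehat\Omega$, and its projection $p(\cdot)$ to the sector. By Lemma~\ref{lem:tree}, the path $p$ is piecewise affine. At a break point $(\nu,q)$ the geodesic passes from one piece to another. The point $(\nu,q-a\nabla\phi(q))$ lies in both pieces for small $a\geq0$. Moving the break point there cannot shorten the geodesic. By the first variation formula, the one-sided velocities $p'_\pm$ satisfy
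\[
\langle p'_+-p'_-,\nabla\phi(q)\rangle\geq0 .
\]
Hence the derivative of $\phi\circ p$ does not drop at the break point. This completes Step~1. We fix such an $\eps<1$.

\smallskip

\noindent\textbf{Step 2.} Definition of $F^\pm$.

\smallskip

Let $f_c^\pm$ be the Busemann functions on $B$ of the two ends of the line $\ell_c\times\{0\}$, normalised by $f^\pm_c(\ell_c(u),0)=\mp u$. They are convex and $1$-Lipschitz, and $f^\pm_{gc}(gb)=f_c^\pm(b)\mp\chi(g)$. Choose $D\geq1$ such that for each edge $g$ with an end $c$ we have
\[
|f^\pm_c\pm\chi(g)|\leq D\eps\rho
\]
on the compact set $\widehat\Omega$ of the sector $C_g$. Put
\[
F_c^\pm=f_c^\pm+Dr,\qquad F_g^\pm=\mp\chi(g)+D\phi .
\]
Measure $\theta$ in $C_g$ from its end $c$. On $\widehat\Omega$ we have $F^\pm_c\geq F^\pm_g$ where $\omega=-1$, and $F^\pm_g\geq F^\pm_c$ where $\omega=1$. So over $C_g$ the formulas
\[
F^\pm=\begin{cases}
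F^\pm_c&\text{for }0\leq\theta<\frac\beta4,\\
\max\{F^\pm_c,F^\pm_g\}&\text{for }\frac\beta8<\theta<\frac\beta2,\\
F^\pm_g&\text{for }\frac{3\beta}8<\theta<\frac{5\beta}8,
\end{cases}
\]
together with the same formulas for the other end of $g$, agree on overlaps. Near the ray of $c$ we have $F^\pm=F^\pm_c$ in all adjacent sectors. Thus $F^\pm$ is well defined, and is locally a maximum of convex functions. This gives (b). Property (a) holds by construction. Property (c) holds for $F^\pm_g$, and it holds for $F_c^\pm$ because $D\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Y}]
Let $\rho_0=\infty$ and $\rho_i=2^{-i-1}R$ for $i\geq1$. For $i\geq1$, take the functions $F^\pm$ of Lemma~\ref{lem:F} with $\rho=\rho_{i+1}$, and put
\[
\Phi_i(b,h)=\max\{F^+(b)+h/\delta,\ F^-(b)-h/\delta\}.
\]
This function on $\{r\geq\rho_{i+1}\}\subset B\times\R$ is continuous and $G$-invariant, and it is locally convex on $\{r>\rho_{i+1}\}$. Its sublevel sets are cocompact, by Lemma~\ref{lem:finite}. Thus we can inductively choose numbers $a_i$ so that the sets
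\[
D_i=\{r\geq\rho_{i+1},\ \Phi_i\leq a_i\}
\]
satisfy $Z\subset D_1\subset D_2\subset\cdots$. Define closed invariant sets
\[
Y=(E\times\R)\cup\bigcup_{i\geq1}\big(D_i\cap\{r\leq\rho_{i-1}\}\big),\qquad Y_n=Y\cup\{r\leq\rho_n\}\quad(n\geq1).
\]
By Lemma~\ref{lem:F}(c) and the inclusions $D_i\subset D_{i+1}$, these sets contain the radial segments of all their points, taken with $h$ constant. Denote their length metrics by $d_Y$ and $d_n$.

\smallskip

\noindent\textbf{Step 1.} Each $Y_n$ is $\CAT(0)$.

\smallskip

On the open set $\{\rho_{i+1}<r<\rho_{i-1}\}$, the set $Y_n$ agrees with
\[
D_i\cup\big(D_{i+1}\cap\{r\leq\rho_i\}\big)\ \text{ if } i<n,\qquad D_n\cup\{r\leq\rho_n\}\ \text{ if } i=n .
\]
On $\{r<\rho_n\}$ it agrees with $B\times\R$. Since $r$ is convex, $Y_n$ is locally a union of at most two closed convex sets. It deformation retracts radially to $E\times\R$, so it is contractible. By Lemma~\ref{lem:two} and the Cartan--Hadamard theorem \cite[Thm~II.4.1]{BH}, it is $\CAT(0)$.

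\smallskip

\noindent\textbf{Step 2.} On $Y$ we have $d_n\leq d_Y\leq d_n+2\rho_n$.

\smallskip

The first inequality holds since $Y\subset Y_n$. For the second, take a path in $Y_n$ with endpoints in $Y$. If it misses $\{r\leq\rho_n\}$, it lies in $Y$. Otherwise, its first and last points in $\{r\leq\rho_n\}$ lie in $Y$, since $Y$ is closed. Replace the subpath between them by its projection to $E\times\R$, together with the radial segments of these two points. The new path lies in $Y$, and is longer by at most $2\rho_n$.

\smallskip

\noindent\textbf{Step 3.} Conclusion.

\smallskip

The metric $d_Y$ induces the subspace topology. Near a point with $r>0$ this holds because $Y$ agrees with some $Y_n$. At a point of $E\times\R$ it holds because each $y\in Y$ is joined to its projection to $E\times\R$ by a radial segment of length $r(y)$. Since $Y$ is closed, it follows that $d_Y$ is complete. By Steps~1 and~2, $(Y,d_Y)$ is a complete length space that is a $4$-point limit of $\CAT(0)$ spaces. Hence it is $\CAT(0)$ \cite[Thm~II.3.9]{BH}.

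The projection $Y\to T\times\R$ is equivariant and $1$-Lipschitz, so the action on $Y$ is free and metrically proper. For each $n$, the set $Y\cap\{r\geq\rho_n\}$ is cocompact, and the rest of $Y$ lies within distance $\rho_n$ of the cocompact set $E\times\R$. So $Y/G$ is complete and totally bounded, and hence compact.
\end{proof}

\section{Assembling the blocks}\label{sec:gluing}

\subsection{The dihedral block}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Fix one of the given $m$, and take $R$ large. By Lemma~\ref{lem:standard}, for each vertex $c$ of $L$ the convex set $B_c\times\R$ contains a copy $Q_c$ of the set $Q$ of Lemma~\ref{lem:spike}. We have $gQ_c=Q_{gc}$. The tips of $Q_c$ are the points $q_{c,g}$, for $g\in c$, with $T$-coordinate $\mu_g$, with $c$-coordinates $(R,l)$ in $C_g$, and with $h=\delta\chi(g)$.

For an edge $g$ with ends $c,c'$, let $\gamma_g$ be the geodesic from $q_{c,g}$ to $q_{c',g}$. It is a straight segment in $\{\mu_g\}\times(K_{\tau_g}\cap C_g)\times\{\delta\chi(g)\}$, perpendicular to the bisector of the sector. Its length is $2(R\sin\frac\beta2-l\cos\frac\beta2)$, and at $q_{c,g}$ it makes the angle $\pi-\frac\beta2$ with $-\partial_y$. By Lemma~\ref{lem:spike},
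\begin{equation}\label{eq:angle}
\text{$\gamma_g$ makes an angle $\geq\pi-\tfrac\beta2-3\delta$ with each geodesic in $Q_c$ from $q_{c,g}$.}
\end{equation}
For large $R$, we have $r\geq R/2$ on all $Q_c$ and $\gamma_g$. Let $Y$ be given by Proposition~\ref{prop:Y} for their union. The sets $Q_c$ and $\gamma_g$ are convex in $B\times\R$, hence in $Y$. Since $d_Y$ is at least the ambient metric, \eqref{eq:angle} holds in $Y$. We now enlarge $Y$ equivariantly three times.

\smallskip

\paragraph{Triangles.} Along each $\gamma_g$ attach the base of a Euclidean isosceles triangle with base angles $\frac\beta2+3\delta$. Its angle at the apex $o'_g$ is $\alpha_m$, and its legs have length
\[
\Lambda'=\frac{R\sin\frac\beta2-l\cos\frac\beta2}{\cos(\frac\beta2+3\delta)} .
\]
The resulting space $Y'$ is $\CAT(0)$ by Reshetnyak's theorem.

Let $W_c$ be the union of $Q_c$ and the legs starting at its tips. Take $a\in Q_c$, and a point $a'$ on the leg starting at $q_{c,g}$. The function $d(a,\cdot)+d(\cdot,a')$ is convex on $\gamma_g$. By \eqref{eq:angle} and the choice of base angle, its derivative at $q_{c,g}$ is nonnegative. So the geodesic from $a$ to $a'$ passes through $q_{c,g}$. It follows that $W_c$ is convex in $Y'$, and is isometric to $W_{\Lambda'}$.

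\smallskip

\paragraph{Collars.} For each $c$, attach $W_c\times[0,1]$ along $W_c=W_c\times\{0\}$. The result is again $\CAT(0)$. Near $o'_g$ it consists of the triangle and two rectangles, one from each end of $g$. It is thus a flat sector of angle $\alpha_m+\pi$, bounded by the two segments $\{o'_g\}\times[0,1]$.

\smallskip

\paragraph{Kites.} Take a Euclidean kite with angles $\pi-\alpha_m,\frac\pi2,\alpha_m,\frac\pi2$, whose two sides at the angle $\pi-\alpha_m$ have length $1$. For each $g$, attach such a kite by gluing these sides to the two segments $\{o'_g\}\times[0,1]$. Denote by $o_g$ the vertex with angle $\alpha_m$. The two sides at $o_g$ have length $\cot(\alpha_m/2)$.

Call the resulting space $Y^+$. Near each point of a kite other than $o_g$, it is isometric to a plane or a half-plane. So $Y^+$ is locally $\CAT(0)$. It is simply connected, since each kite is attached along an arc. The action of $G$ on $Y^+$ is free, proper and cocompact. Let $M_m=Y^+/G$, and let $o$ be the common image of the points $o_g$.

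\smallskip

The free sides of the kites prolong the legs in $W_c\times\{1\}$. Together they form a copy $W_c^+$ of $W_\Lambda$, where
\[
\Lambda=\Lambda'+\cot(\alpha_m/2).
\]
As $R$ varies, $\Lambda$ takes all sufficiently large values. So we can choose $R=R(m)$ so that $\Lambda$ is the same for all the given $m$, and we use this $\Lambda$ in Definition~\ref{def:N}.

Two distinct sets $W_c^+,W_{c'}^+$ meet only if $c,c'$ are the ends of an edge $g$, and then only at $o_g$. The stabiliser of $W^+_{\langle s\rangle}$ is $\langle s\rangle$, and $s$ acts on it as the shift. The same holds for $t$. So the images $N_s,N_t\subset M_m$ of these sets are copies of $N$ meeting only at $o$. Lifting $o$ to $o_1$ gives (i). Properties (ii) and (iii) are provided by the kites and the collars.
\end{proof}

\subsection{The classifying space}
We will use Moussong's Lemma \cite{Mou}, see also \cite[Lem~I.7.4]{Dav}. Consider a finite piecewise spherical simplicial complex whose edges have lengths $d_{ij}\geq\frac\pi2$. It is $\CAT(1)$ provided that each set of pairwise adjacent vertices for which the matrix $(\cos d_{ij})$ is positive definite spans a simplex.

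\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a triangle of the defining graph \emph{wide} if at least two of its labels are $\geq3$. By hypothesis, the labels $p,q,r$ of a wide triangle satisfy $\frac1p+\frac1q+\frac1r<1$. This sum is then at most $\frac{41}{42}$, so
\begin{equation}\label{eq:wide}
\alpha_p+\alpha_q+\alpha_r\geq2\pi+\frac\pi{42}-18\delta>2\pi .
\end{equation}
Call $I\subseteq S$ \emph{spherical} if it spans a complete subgraph with no wide triangle. Then the edges in $I$ with label $\geq3$ are disjoint. These edges and the remaining vertices of $I$ are the \emph{components} of $I$. The Artin group $A_I$ is the direct product of the Artin groups of the components.

Apply Theorem~\ref{thm:blocks} to the labels $m\geq3$ of the defining graph. For spherical $I$, let $M_I$ be the product of a copy of $N$ for each component $\{s\}$, and a copy of $M_{m_{st}}$ for each component $\{s,t\}$. In particular $M_\emptyset$ is a point. Each $M_I$ is compact and locally $\CAT(0)$, with $\pi_1M_I=A_I$.

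For $I\subseteq I'$, the base points and the inclusions $N_s,N_t\subset M_{m_{st}}$ give compatible embeddings $M_I\subseteq M_{I'}$. Let $M$ be the union of all $M_I$ glued along these embeddings, with the length metric. It is compact, and $M_I\cap M_{I'}=M_{I\cap I'}$.

\smallskip

\noindent\textbf{Step 1.} $\pi_1M=A_S$.

\smallskip

The spaces $M_I$ are connected and contain the base point. They are absolute neighbourhood retracts, being locally $\CAT(0)$ \cite{Kra}, and the family is closed under intersection. By van Kampen's theorem, $\pi_1M$ is the colimit of the groups $A_I$. Each vertex and each edge of the defining graph is spherical, so this colimit is $A_S$.

\smallskip

\noindent\textbf{Step 2.} The local structure of $M$.

\smallskip

Let $x\in M$, and let $I$ be the smallest spherical set with $x\in M_I$. A small neighbourhood of $x$ meets only those $M_{I'}$ with $I'\supseteq I$. Consider a component of such an $I'$ that is not contained in $I$. There are two cases.
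\begin{itemize}
\item It is disjoint from $I$. Then the corresponding coordinate of $x$ is $o$. Near it, the factor of $M_{I'}$ is an interval ending at $o$, or a sector of angle $\alpha_m$.
\item It is a pair $\{s,t\}$ with $s\in I$ and $t\notin I$. Then $\{s\}$ is a component of $I$, and by minimality of $I$ the corresponding coordinate of $x$ lies in $N_s-\{o\}$. Near it, the factor of $M_{I'}$ is $N\times[0,1)$, by Theorem~\ref{thm:blocks}(iii).
\end{itemize}
So near $x$, the space $M_{I'}$ is the product of $M_I$ with the Euclidean cone over a spherical simplex. This simplex has vertex set $I'-I$, and each of its edges $tt'$ has length $\alpha_{m_{tt'}}$. These descriptions are compatible with inclusions. Hence near $x$, the space $M$ is the product of $M_I$ with the Euclidean cone over the complex $\Sigma_I$ formed by all these simplices.

\smallskip

\noindent\textbf{Step 3.} $\Sigma_I$ is $\CAT(1)$.

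\smallskip

All edges of $\Sigma_I$ have length at least $\frac\pi2$. Let $U$ be a set of pairwise adjacent vertices of $\Sigma_I$ with positive definite cosine matrix. The union of $I$ with any one or two elements of $U$ is spherical. So $I\cup U$ spans a complete subgraph, and any wide triangle in it lies in $U$. But any three vertices of $U$ have the edge lengths of a nondegenerate spherical triangle, whose perimeter is less than $2\pi$. By \eqref{eq:wide}, they do not form a wide triangle. Thus $I\cup U$ is spherical, and $U$ spans a simplex of $\Sigma_I$. Moussong's Lemma now applies.

\smallskip

By Steps~2 and~3 and \cite[Thm~II.3.14]{BH}, the compact space $M$ is locally $\CAT(0)$. Its universal cover is a proper $\CAT(0)$ space, on which $A_S$ acts freely, properly and cocompactly by Step~1.
\end{proof}

\begin{thebibliography}{BM10}

\bibitem[ABB]{ABB} S.~B. Alexander, I.~D. Berg and R.~L. Bishop, \emph{Geometric curvature bounds in Riemannian manifolds with boundary}, Trans. Amer. Math. Soc. \textbf{339} (1993), 703--716.

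\bibitem[AS]{AS} K.~I. Appel and P.~E. Schupp, \emph{Artin groups and infinite Coxeter groups}, Invent. Math. \textbf{72} (1983), 201--220.

\bibitem[Bel]{Bell} R.~W. Bell, \emph{Three-dimensional FC Artin groups are CAT(0)}, Geom. Dedicata \textbf{113} (2005), 21--53.

\bibitem[BC]{BC} N.~Brady and J.~Crisp, \emph{Two-dimensional Artin groups with CAT(0) dimension three}, Geom. Dedicata \textbf{94} (2002), 185--214.

\bibitem[Bra]{Bra} T.~Brady, \emph{Artin groups of finite type with three generators}, Michigan Math. J. \textbf{47} (2000), 313--324.

\bibitem[BM00]{BM} T.~Brady and J.~McCammond, \emph{Three-generator Artin groups of large type are biautomatic}, J. Pure Appl. Algebra \textbf{151} (2000), 1--9.

\bibitem[BM10]{BM2} T.~Brady and J.~McCammond, \emph{Braids, posets and orthoschemes}, Algebr. Geom. Topol. \textbf{10} (2010), 2277--2314.

\bibitem[BH]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

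\bibitem[Ch1]{Ch} R.~Charney, \emph{The Tits conjecture for locally reducible Artin groups}, Internat. J. Algebra Comput. \textbf{10} (2000), 783--797.

\bibitem[Ch2]{ChP} R.~Charney, \emph{Problems related to Artin groups}, problem list.

\bibitem[CD1]{CD} R.~Charney and M.~W. Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. \textbf{8} (1995), 597--627.

\bibitem[CD2]{CD2} R.~Charney and M.~W. Davis, \emph{Finite $K(\pi,1)$s for Artin groups}, in: Prospects in topology, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 110--124.

\bibitem[Dav]{Dav} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[Hae]{Hae} T.~Haettel, \emph{XXL type Artin groups are CAT(0) and acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{72} (2022), 2541--2555.

\bibitem[HKS]{HKS} T.~Haettel, D.~Kielak and P.~Schwer, \emph{The 6-strand braid group is CAT(0)}, Geom. Dedicata \textbf{182} (2016), 263--286.

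\bibitem[Hec]{Hec} E.~Hecke, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung}, Math. Ann. \textbf{112} (1936), 664--699.

\bibitem[Jeo]{Jeo} S.~Jeong, \emph{The seven-strand braid group is CAT(0)}, Manuscripta Math. \textbf{171} (2023), 563--581.

\bibitem[Kra]{Kra} L.~Kramer, \emph{On the local structure and the homology of CAT($\kappa$) spaces and euclidean buildings}, Adv. Geom. \textbf{11} (2011), 347--369.

\bibitem[MP]{MP} A.~Martin and P.~Przytycki, \emph{Acylindrical actions for two-dimensional Artin groups of hyperbolic type}, arXiv:1906.03154.

\bibitem[Mou]{Mou} G.~Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, Ohio State University, 1988.

\bibitem[OAI]{OAI} OpenAI, \emph{An Artin group with no geometric CAT(0) action}, preprint, September 2026, \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
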